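# The valley Delta conjecture and the multispecies zero range process

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the valley version of the Delta conjecture of Haglund, Remmel and Wilson, its extension by Qiu and Wilson, and a compositional refinement. The proof identifies valley-decorated Dyck paths with histories of a discrete-time multispecies zero range process whose site rates form a geometric progression. The rise and valley generating functions then become the trace of one operator, computed in two bases. The same trace gives a positive combinatorial formula, with both $q$ and $t$ general, for $\Theta_{e_k}\Theta_{e_l}\nabla e_{n-k-l}$. In particular this function is Schur positive.

## 1. Introduction

Ayyer, Mandelshtam and Martin [1] expressed the modified Macdonald polynomials $\widetilde H_\lambda(X;q,t)$ through a statistic coming from queues. In [2] they used it to solve the multispecies totally asymmetric zero range process (mTAZRP) on a ring. In that connection one of the two Macdonald parameters equals $1$. Here we put the same process on a half-line and let the second parameter govern the site rates. This turns the process into a tool for proving identities with both parameters general.

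The identities concern operators that are diagonal in the basis $\widetilde H_\lambda$. The shuffle theorem, conjectured in [12] and proved by Carlsson and Mellit [6], writes $\nabla e_n$ as a sum over labelled Dyck paths. The *Delta conjecture* of Haglund, Remmel and Wilson [14] proposes two such formulas for the more general function $\Delta'_{e_{n-k-1}}e_n$. One decorates $k$ rises of the path, and the other decorates $k$ valleys.

The rise version was proved by D'Adderio and Mellit [10] and by Blasiak, Haiman, Morse, Pun and Seelinger [4]; see [23] for a recent nonsymmetric development. The valley version is known when $q=0$ or $t=0$ [11, 24] and in the Schröder case [7]. To our knowledge the general case has remained open.

**Main Result.** *For $0\le k<n$,*
$$\Delta'_{e_{n-k-1}}e_n=\sum_P q^{\operatorname{dinv}(P)}t^{\operatorname{area}(P)}x^P,$$
*where $P$ runs over positively labelled Dyck paths of size $n$ with $k$ decorated contractible valleys.*

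The left side equals $\Theta_{e_k}\nabla e_{n-k}$, in terms of the Theta operators of D'Adderio, Iraci and Vanden Wyngaerd [9]. They conjectured that the functions $\Theta_{e_k}\Theta_{e_l}\nabla e_{n-k-l}$ give the graded character of the coinvariant ring of $S_n$ with two sets of commuting and two sets of anticommuting variables. They proposed a path formula for these functions at $q=1$, and a formula at $t=0$ was proved in [17]. Our second theorem gives a positive formula for all $q$ and $t$.

Section 2 states the results and describes the particle system. Section 3 collects the algebraic background. Section 4 realizes a step of the particle system as multiplication by a symmetric polynomial, and Section 5 converts decorated paths into particle histories. Section 6 compares two computations of a trace. Section 7 treats two Theta operators. Section 8 completes the proofs and poses some questions.

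## 2. Main results and related work

### 2.1. Definitions and main results

The symmetric function operators are recalled in Section 3.1. We write $\chi(\cdot)$ for the indicator of a statement.

A *Dyck path* of size $n$ is a word in $n$ north steps $N$ and $n$ east steps $E$ whose *height* $\#N-\#E$ is nonnegative on every prefix. *Row* $i$ is the $i$th north step, and $a_i$ is the height at which it starts.

**Definition 2.1.** Row $i\ge2$ is a *rise* if $a_i=a_{i-1}+1$. A *labelling* is a word $w\in\mathbb N^n$ with $w_1>0$ and with $w_i>w_{i-1}$ at every rise. It is *positive* if it has no zero. Its monomial is $x^P=\prod_i x_{w_i}$.

Row $i\geq 2$ is a *contractible valley* if $a_i<a_{i-1}$, or if $a_i=a_{i-1}$ and $w_i>w_{i-1}$. A *diagonal inversion* is a pair $i<j$ such that
$$a_i=a_j,\ w_i<w_j\qquad\text{or}\qquad a_i=a_j+1,\ w_i>w_j .$$
For an undecorated path, $\operatorname{dinv}$ is the number of diagonal inversions.

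**Definition 2.2.** A *rise-decorated path* is a labelled Dyck path with a chosen set $R$ of rises. Its dinv is the number of diagonal inversions, and its area is $\sum_{i\notin R}a_i$.

A *valley-decorated path* is a labelled Dyck path with a chosen set $V$ of contractible valleys. Its statistics are
$$\operatorname{area}=\sum_i a_i,\qquad \operatorname{dinv}=\#\{\text{diagonal inversions }(i,j):i\notin V\}-|V| .$$

In both cases, list the undecorated rows in order and break the list before each row with $a_i=0$. The lengths of the pieces form the *composition* of the path.

Let $\operatorname{Rise}_{\alpha,k}$ and $\operatorname{Val}_{\alpha,k}$ be the sums of $q^{\operatorname{dinv}}t^{\operatorname{area}}x^P$ over paths of the two kinds with composition $\alpha$ and $k$ decorations.

**Theorem 2.3.** *For every nonempty composition $\alpha$ and every $k\ge0$,*
$$\operatorname{Val}_{\alpha,k}=\operatorname{Rise}_{\alpha,k}.$$

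**Corollary 2.4.** *For all such $\alpha$ and $k$, and for $n>k$ and $j\ge0$,*
$$\Theta_{e_k}\nabla C_\alpha=\operatorname{Val}_{\alpha,k}\big|_{x_0=0},\qquad
\Delta_{h_j}\Delta'_{e_{n-k-1}}e_n=[x_0^j]\sum_{\alpha\vDash n+j-k}\operatorname{Val}_{\alpha,k}.$$

The second identity was conjectured by Qiu and Wilson [22], and its case $j=0$ is the Main Result. We have not seen the first identity stated before.

For two Theta operators we colour the east steps. The *level* of an east step is the height at which it starts.

**Definition 2.5.** Take a positively labelled Dyck path and declare each east step plain, red or blue. A *cut* is a plain step, or a red step that immediately follows a blue step. We call the result a *coloured path* if its last step is plain and every east step followed by a north step is a cut.

Its area is the sum of the heights at which the cuts end. Its dinv is the number of diagonal inversions. Its $\operatorname{einv}$ is the number of pairs of east steps $\sigma,\tau$, with $\sigma$ before $\tau$, of the following two types:

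1. $\sigma$ is red, $\tau$ has the same level, and $\tau$ is blue or is the last step of the path;
2. $\sigma$ is blue, $\tau$ is red and one level lower, and $\tau$ does not immediately follow $\sigma$.

**Theorem 2.6.** *For $k,l\ge0$ with $k+l<n$,*
$$\Theta_{e_k}\Theta_{e_l}\nabla e_{n-k-l}=\sum_P q^{\operatorname{dinv}(P)-\operatorname{einv}(P)}\,t^{\operatorname{area}(P)}x^P,$$
*where $P$ runs over coloured paths of size $n$ with $k$ red and $l$ blue steps. Every exponent of $q$ is nonnegative, and all Schur coefficients lie in $\mathbb N[q,t]$.*

**Example 2.7.** Let $n=3$ and $k=l=1$, and write $r,b$ for red and blue steps. The three coloured shapes are $NNNrbE$, $NNNbrE$ and $NNbrNE$. They contribute $s_{111}$, $t\,s_{111}$ and $s_{21}+q\,s_{111}$. Hence $\Theta_{e_1}\Theta_{e_1}e_1=s_{21}+(1+q+t)s_{111}$.

*Proof sketch.* Each undecorated east step of a valley-decorated path corresponds to a particle, and the labels are the times at which the particles act. In a suitable polynomial basis, time step $r$ is multiplication by $\prod_i(1+x_rz_i)$. The site rates are $0,v,vt,vt^2,\dots$. Moving all particles down one site amounts to dividing by $\prod_i(z_i-v)$ and rescaling the variables by $t$. So the valley sum is a trace. Computing this trace in the basis attached to the rates $0,0,0,\dots$ gives the rise sum.

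### 2.2. Multispecies totally asymmetric zero range process

Fix parameters $\mathbf c=(c_0,c_1,\dots)$. Particles $1,\dots,m$ occupy sites in $\mathbb N$, with no limit on the number per site. A smaller index means a stronger particle. A configuration is a vector $\mathbf h\in\mathbb N^m$.

In one *round*, each particle *jumps* from its site $h$ to $h+1$, *stalls* at $h$, or is *idle*. Jumps and stalls are *events*. If an event $\beta$ of particle $j$ ends at site $s$, put
$$d(\beta)=\#\{i<j:\text{particle } i\text{ is at } s \text{ both before and after the round}\}.$$
In a round with variable $x$, a jump has weight $xq^{d(\beta)}$, a stall at $s$ has weight $xc_sq^{d(\beta)}$, and an idle particle has weight $1$. Weights multiply. Let $A_x(\mathbf h,\mathbf g)$ be the total weight of the rounds leading from $\mathbf h$ to $\mathbf g$.

To recover the mTAZRP, take $c_0=0$ and $c_s>0$ for $s\geq1$, and put $\kappa(\mathbf h)=\prod_j\prod_{s=1}^{h_j}(-c_s)$. Then
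$$Q(\mathbf g,\mathbf h)=-\frac{\kappa(\mathbf g)}{\kappa(\mathbf h)}\,[x]A_x(\mathbf h,\mathbf g)$$
is a Markov generator under which the $a$th strongest particle at site $s$ moves to $s-1$ at rate $c_sq^{a-1}$. This is the process of [1, §2.2] on a half-line, with our $q$ in the place of their $t$.

From now on we use only the labels $0,1,\dots,L$, with $L$ arbitrary. A *history* is a sequence of rounds with variables $x_0,\dots,x_L$ in which particle $1$ is idle during round $0$. Let $Z_{\mathbf c}(\mathbf h,\mathbf g)$ be the total weight of the histories from $\mathbf h$ to $\mathbf g$.

### 2.3. Related work

The closest earlier work is [3, 4], where nonsymmetric Hall–Littlewood polynomials, a Cauchy identity and Pieri rules are used to prove the rise version. Our computations at $\mathbf c=\mathbf 0$ recast that method. The new step is to evaluate the resulting trace in a second basis.

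The kernel in Section 3.3 is a specialization of that of Mimachi and Noumi [19]. The link between Hecke operators and this particle system is due to Takeyama [25], and our polynomials $\Psi_{\mathbf h}$ are in the spirit of the nonsymmetric spin Hall–Littlewood functions of Borodin and Wheeler [5]. The schedule formulas of [15, 18] suggested the particle model.

Theta operators have also been related to Neguț operators in [8], and we claim no novelty for the identity in Proposition 7.1. For Theta operators at $t=1$, see [16].

## 3. Background and preliminaries

### 3.1. Symmetric function operators

Let $M=(1-q)(1-t)$. Let $B_\mu=\sum q^it^j$, summed over the cells $(i,j)$ of $\mu$, where the corner cell is $(0,0)$. The operators $\Delta_f,\Delta'_f,\nabla,\Gamma_\gamma,\Pi$ act on $\widetilde H_\mu$ with respective eigenvalues
$$f[B_\mu],\quad f[B_\mu-1],\quad \prod q^it^j,\quad \prod(1-\gamma q^it^j),\quad \prod_{(i,j)\ne(0,0)}(1-q^it^j).$$
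For $f$ of positive degree, $\Theta_{e_k}f=\Pi\big(e_k[X/M]\,\Pi^{-1}f\big)$. The functions $C_\alpha$ of [13] are $\mathbb C_{\alpha_1}\cdots\mathbb C_{\alpha_\ell}1$, where
$$\mathbb C_af=(-q)^{1-a}[z^a]\,f\big[X-(1-q^{-1})/z\big]\sum_{r\ge0}h_rz^r .$$

We use the two known forms of the rise version.

**Theorem 3.1** ([10] and [4], respectively). *We have*
$$\Theta_{e_k}\nabla C_\alpha=\operatorname{Rise}_{\alpha,k}\big|_{x_0=0},\qquad
\Delta_{h_j}\Delta'_{e_{n-k-1}}e_n=[x_0^j]\sum_{\alpha\vDash n+j-k}\operatorname{Rise}_{\alpha,k}.$$

### 3.2. Hecke operators and a family of bases

Polynomials in $z_1,\dots,z_m$ have coefficients in $\mathbb Q(q)[t,u,v,x_0,\dots,x_L]$, and the $c_s$ lie in this ring. Let $s_i$ exchange $z_i$ and $z_{i+1}$. The Demazure–Lusztig operators are
$$T_if=qf-(z_i-qz_{i+1})\frac{f-s_if}{z_i-z_{i+1}} .$$
They satisfy the braid relations and $(T_i-q)(T_i+1)=0$, and $T_i$ commutes with multiplication by functions symmetric in $z_i,z_{i+1}$. For a constant $c$,
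$$T_i(z_{i+1}-c)=z_i-qc. \tag{3.1}$$

Put $\pi_h(z)=\prod_{s<h}(z-c_s)$. Define $\Psi_{\mathbf h}=\Psi^{\mathbf c}_{\mathbf h}$ for $\mathbf h\in\mathbb N^m$ by
$$\Psi_{\mathbf h}=\prod_j\pi_{h_j}(z_j)\quad\text{if } h_1\le\dots\le h_m,\qquad \Psi_{s_i\mathbf h}=T_i\Psi_{\mathbf h}\quad\text{if } h_i<h_{i+1}.$$
This is the usual construction of a parabolic Hecke module. The braid relations make it consistent and give $T_i\Psi_{\mathbf h}=q\Psi_{\mathbf h}$ when $h_i=h_{i+1}$.

Write $F_{\mathbf h}=\Psi^{\mathbf 0}_{\mathbf h}$, and extend to $\mathbf h\in\mathbb Z^m$ by $F_{\mathbf h+\mathbf 1}=z_1\cdots z_mF_{\mathbf h}$, where $\mathbf 1=(1,\dots,1)$. The polynomial $F_{\mathbf h}$ is homogeneous and specializes to $z^{\mathbf h}$ at $q=1$. So the $F_{\mathbf h}$ with $\mathbf h\in\mathbb N^m$ form a basis of the polynomials. Since $\Psi_{\mathbf h}$ equals $F_{\mathbf h}$ plus terms of lower degree, the $\Psi_{\mathbf h}$ also form a basis.

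**Lemma 3.2.** *Suppose $c_0=0$.*

1. $\Psi_{(0,\mathbf a)}=\Psi_{\mathbf a}(z_2,\dots,z_m)$.
2. $\Psi_{(\mathbf a,h)}\big|_{z_m=0}=\chi(h=0)\,\Psi_{\mathbf a}(z_1,\dots,z_{m-1})$.
3. *The span of the $\Psi_{\mathbf h}$ with a given zero set $S=\{j:h_j=0\}$ does not depend on $\mathbf c$.*

*Proof.* Part (1) is immediate from the definition.

For (2), the operators $T_1,\dots,T_{m-2}$ commute with setting $z_m=0$, so we may assume that $\mathbf a$ is weakly increasing. Insert $h$ into $\mathbf a$ after all entries that are at most $h$, say in position $p$, and call the result $\mathbf h^+$. Then $\Psi_{(\mathbf a,h)}=T_{m-1}\cdots T_p\Psi_{\mathbf h^+}$. By the definition of $T_i$,
$$(T_if)\big|_{z_{i+1}=0}=\big((q-1)f+s_if\big)\big|_{z_{i+1}=0}.$$
In our product, the polynomial to which $T_i$ is applied is divisible by $z_{i+1}$, because $h^+_{i+1}>0$. So the first term vanishes at every stage. Setting $z_m=0$ therefore gives $\pi_h(0)\prod_{j<m}\pi_{a_j}(z_j)$.

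For (3), if $S=\{1,\dots,r\}$ the span consists of $z_{r+1}\cdots z_m$ times all polynomials in $z_{r+1},\dots,z_m$. If $i\in S$ and $i+1\notin S$, then $T_i$ carries the span for $S$ onto the span for $s_iS$. Every set arises in this way. ∎

### 3.3. A projection onto polynomials

Let $\operatorname{CT}$ denote the constant term in the $z_i$, and put
$$\Omega=\prod_{i<j}\frac{1-z_j/z_i}{1-qz_j/z_i},\qquad
K_m(z;y)=\frac{\prod_{i<j}(1-qy_j/z_i)}{\prod_{i\le j}(1-y_j/z_i)} .$$
The indices run over $1,\dots,m$, and we expand in the displayed ratios. For a Laurent polynomial $f$ define
$$(\Pr f)(y)=\operatorname{CT}\big(f(z)K_m(z;y)\,\Omega\big),$$
and then rename $y$ as $z$. The map $\Pr$ preserves degree and kills terms of negative total degree. It therefore extends to a polynomial times a power series in the $z_i^{-1}$.

**Lemma 3.3.**

1. *$\Pr f=f$ for every polynomial $f$.*
2. *If $f=\sum_{r\ge0}z_1^{-r}f_r(z_2,\dots,z_m)$, then $\Pr f=\Pr f_0$, the latter taken in the variables $z_2,\dots,z_m$.*
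3. *$\Pr$ commutes with every $T_i$, and its kernel is stable under multiplication by each $z_i^{-1}$.*
4. *$\Pr F_{\mathbf h}=0$ if some $h_i<0$.*

*Proof.* (1) Negative powers of $z_m$ come only from $(1-y_m/z_m)^{-1}$. So taking the constant term in $z_m$ substitutes $z_m=y_m$. The remaining factors of $K_m\Omega$ that contain $y_m$ then cancel, and we conclude by induction.

(2) No positive power of $z_1$ occurs, so the constant term in $z_1$ is obtained by setting $z_1^{-1}=0$.

(3) Put $\langle f,g\rangle=\operatorname{CT}(fg\,\Omega)$. By (1), the coefficients of $K_m$ are linearly independent. A dimension count in each degree shows that they span the polynomials in the $z_i^{-1}$. So $\ker\Pr$ is the orthogonal complement of this ring, which gives the second claim.

Write $\Omega=\frac{z_i-z_{i+1}}{z_i-qz_{i+1}}\Omega'$, where $\Omega'$ is $s_i$-invariant. Then
$$\langle (q-T_i)f,g\rangle=\operatorname{CT}\big((f-s_if)\,g\,\Omega'\big),$$
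which is symmetric in $f$ and $g$. So $T_i$ is self-adjoint. It preserves the polynomials in the $z_j^{-1}$, and hence preserves $\ker\Pr$. It also preserves the image of the projection $\Pr$, so the two commute.

(4) By (3) we may assume that $\mathbf h$ is weakly increasing. Then (2) applies. ∎

Since $K_m|_{y_m=0}=K_{m-1}$, we have
$$(\Pr f)(y_1,\dots,y_{m-1},0)=\operatorname{CT}\big(f\,K_{m-1}(z;y)\,\Omega\big). \tag{3.2}$$
On the right, take the constant term in $z_m$ first. What remains is the projection in $m-1$ variables. By Lemma 3.3(3), if $\psi$ is a polynomial in $z_1^{-1},\dots,z_{m-1}^{-1}$, then
$$\Pr(\psi f)\big|_{z_m=0}=\Pr\big(\psi\cdot(\Pr f)|_{z_m=0}\big). \tag{3.3}$$

## 4. Rounds as multiplication operators

**Proposition 4.1.** *For all $\mathbf c$ and $\mathbf h$,*
$$\prod_{j=1}^m(1+xz_j)\;\Psi_{\mathbf h}=\sum_{\mathbf g}A_x(\mathbf h,\mathbf g)\,\Psi_{\mathbf g}.$$

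*Proof.* First let $\mathbf h$ be weakly increasing. For $\epsilon\in\{0,1\}^m$ put $r_j=\#\{i>j:h_i=h_j,\ \epsilon_i=0\}$. We claim that
$$\Psi_{\mathbf h+\epsilon}=\Psi_{\mathbf h}\prod_{\epsilon_j=1}\big(z_j-q^{r_j}c_{h_j}\big). \tag{4.1}$$
This is the definition when $\epsilon$ is weakly increasing on each block of equal entries of $\mathbf h$. By (3.1), it is preserved when an adjacent pair $(0,1)$ inside a block is replaced by $(1,0)$. This proves (4.1).

Now expand the factors $1+xz_j$ in the order $j=m,\dots,1$, using
$$1+xz_j=x\big(z_j-q^{r_j}c_{h_j}\big)+\big(1+xq^{r_j}c_{h_j}\big).$$
The coefficient of $\Psi_{\mathbf h+\epsilon}$ is $x^{|\epsilon|}\prod_{\epsilon_j=0}(1+xq^{r_j}c_{h_j})$. Because $\mathbf h$ is increasing, every jump has $d=0$. Among the particles that remain at a given site, the values of $r_j$ and the values of $d$ both run through $0,1,2,\dots$. So this coefficient is $A_x(\mathbf h,\mathbf h+\epsilon)$.

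Next suppose the formula holds for $\mathbf h$, with $h_i<h_{i+1}$, and apply $T_i$. Each $\mathbf g$ that occurs has $g_i\le g_{i+1}$.

- If $g_i<g_{i+1}$, then $T_i\Psi_{\mathbf g}=\Psi_{s_i\mathbf g}$, and exchanging particles $i$ and $i+1$ changes no weight.
- If $g_i=g_{i+1}$, then $T_i\Psi_{\mathbf g}=q\Psi_{\mathbf g}$. Here particle $i$ has jumped to the site where particle $i+1$ remains. Exchanging the two raises $d$ for this jump by one and changes nothing else.

Thus the formula holds for $s_i\mathbf h$. ∎

We also need two Pieri rules for the $F_{\mathbf h}$, which are versions of those in [4]. Let $\mathbf 1_J$ be the indicator vector of a set $J$. For $\mathbf g\le\mathbf h$ componentwise, put
$$b(\mathbf h,J)=\#\{i<j: i\in J,\ j\notin J,\ h_i=h_j+1\},$$
$$e(\mathbf h,\mathbf g)=\sum_{i<j}\#\big([g_i,h_i-1]\cap[g_j,h_j]\big),$$
where the brackets denote intervals of integers.

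**Lemma 4.2.** *We have*
$$\prod_j(1+u/z_j)\,F_{\mathbf h}=\sum_J u^{|J|}q^{b(\mathbf h,J)}F_{\mathbf h-\mathbf 1_J}, \tag{4.2}$$
$$\prod_j(1-u/z_j)^{-1}F_{\mathbf h}=\sum_{\mathbf g\le\mathbf h}u^{|\mathbf h|-|\mathbf g|}q^{e(\mathbf h,\mathbf g)}F_{\mathbf g}. \tag{4.3}$$

*Proof.* For (4.2), take Proposition 4.1 with $\mathbf c=\mathbf 0$ and $x=1/u$, and multiply by $u^m/(z_1\cdots z_m)$. The set $J$ consists of the particles that do not jump.

For (4.3), fix $\mathbf g\le\mathbf h$ with $I=\{j:g_j<h_j\}$ nonempty. By (4.2) it suffices to show that
$$\sum_{J\subseteq I}(-1)^{|J|}q^{\,b(\mathbf h,J)+e(\mathbf h-\mathbf 1_J,\mathbf g)}=0 .$$
Among the $p\in I$ with $h_p$ maximal, choose the largest. We check that adding $p$ to a set $J\not\ni p$ preserves the exponent.

Consider a pair $i<p$. If $i\notin I$, it contributes nothing. If $i\in I$, then $h_i\le h_p$. So it contributes nothing to $b$, and its contribution to $e$ does not change.

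Consider a pair $p<j$. Its contribution to $e$ drops by one exactly when $g_j\le h_p-1\le h_j-\chi(j\in J)$. If $j\in I$ then $h_j<h_p$, and otherwise $g_j=h_j$. In both cases the condition says that $j\notin J$ and $h_p=h_j+1$. This is exactly when the contribution to $b$ rises by one. ∎

## 5. Proof of Theorem 2.3: paths as histories

From now on
$$\mathbf c=(0,\,v,\,vt,\,vt^2,\dots).$$
Fix a composition $\alpha=(\alpha_1,\dots,\alpha_\ell)$ of $m$. Let $\mathcal A_\alpha$ be the set of $\mathbf a\in\mathbb N^{m-1}$ whose zero set is $\{\alpha_1,\ \alpha_1+\alpha_2,\ \dots,\ \alpha_1+\dots+\alpha_{\ell-1}\}$.

### 5.1. Decorated valleys

**Proposition 5.1.** *We have*
$$\sum_k v^k\operatorname{Val}_{\alpha,k}=\sum_{\mathbf a\in\mathcal A_\alpha}t^{|\mathbf a|}\,Z_{\mathbf c}\big((0,\mathbf a),\,(\mathbf a,0)+\mathbf 1\big).$$
*The identity comes from a bijection between paths and histories under which $\operatorname{dinv}=\sum_\beta d(\beta)$.*

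*Proof.* Write $\mathbf h=(0,\mathbf a)$ and $h_{m+1}=0$, so that particle $j$ travels from $h_j$ to $h_{j+1}+1$. We discard histories with a stall at site $0$, since they have weight zero.

*The bijection.* For $j=1,\dots,m$ in turn, read the events of particle $j$ in time order. Write $N$ for a jump and a marked corner $EN$ for a stall, and finish with an unmarked $E$. Label each north step by the round of its event. The result is a Dyck path in which an event ending at site $s$ gives a row with $a_i=s-1$. Decorate the rows that come from stalls.

Conversely, given a valley-decorated path, mark the corner $EN$ at each decorated row and break the path after each unmarked $E$. Two consecutive rows lie in the same piece exactly when the second is a rise, or is decorated and starts at the same height as the first. So the conditions on rises and contractible valleys say precisely that labels increase within each piece. Particle $1$ has at least one event, so the condition $w_1>0$ says that it is idle in round $0$. We have a bijection.

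*Area and composition.* Deleting the marked corners leaves a Dyck path of size $m$ whose $j$th east step ends at height $h_{j+1}$. Its composition is $\alpha$ exactly when $\mathbf a\in\mathcal A_\alpha$. In a Dyck path, the north steps starting at a given height are as many as the east steps ending there. So the undecorated rows have total area $|\mathbf a|$. A stall at $s$ adds $s-1$ to the area, in agreement with $c_s=vt^{s-1}$.

*Diagonal inversions.* Let $\beta$ be an event of particle $j$ in round $r$, ending at site $s\ge1$. An earlier undecorated row forms a diagonal inversion with $\beta$ exactly when it is a jump into $s$ before round $r$, or a jump out of $s$ after round $r$.

Suppose particle $i<j$ is at $g_i$ just before round $r$ and at $g_i'$ just after it. The number of such jumps made by particle $i$ is
$$\big(\chi(g_i\ge s)-\chi(h_i\ge s)\big)+\big(\chi(h_{i+1}\ge s)-\chi(g_i'\ge s+1)\big).$$
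We have $\chi(g_i\ge s)-\chi(g'_i\ge s+1)=\chi(g_i=g_i'=s)$. The other two terms telescope when we sum over $i<j$. Since $h_1=0$ and $h_j\le s$, the total is
$$d(\beta)+\chi(h_j=s).$$

If $\beta$ is a jump, then $h_j<s$, and the earlier rows of particle $j$ contribute nothing. If $\beta$ is a stall, those rows contribute $\chi(h_j<s)$. So $\beta$ is the second row of $d(\beta)+\chi(\beta\text{ is a stall})$ counted inversions. Summing over $\beta$ and subtracting the number of decorations gives $\operatorname{dinv}=\sum_\beta d(\beta)$. ∎

### 5.2. Decorated rises

Suppose a labelled Dyck path is factored into $m$ blocks
$$N^{\,p_j-h_j}E^{\,p_j-g_j+1}\qquad(1\le j\le m). \tag{5.1}$$
Here block $j$ starts at height $h_j$, climbs to $p_j\geq h_j$, and ends with an east step of level $g_j=h_{j+1}+1\le p_j$. The labels define a history without stalls from $\mathbf h$ to $\mathbf p$, with one particle for each block.

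**Lemma 5.2.** *For this history, $\operatorname{dinv}=\sum_\beta d(\beta)+e(\mathbf p,\mathbf g)$.*

*Proof.* Apply Proposition 5.1 to the undecorated path, which has one particle for each east step. Block $i$ supplies its climbing particle, followed by motionless particles at the sites $p_i-1,\dots,g_i$.

A motionless particle at $s$ is counted once for each later north step ending at height $s$. The path after block $i$ starts and ends below $s$, so this is also the number of its east steps of level $s$. There is one such step for each $j>i$ with $s\in[g_j,p_j]$. The motionless particles therefore contribute $e(\mathbf p,\mathbf g)$. ∎

**Proposition 5.3.** *Writing $\mathbf g=(\mathbf a,0)+\mathbf 1$, we have*
$$\sum_k v^k\operatorname{Rise}_{\alpha,k}=\sum_{\mathbf a\in\mathcal A_\alpha}t^{|\mathbf a|}\sum_{\mathbf p\ge\mathbf g}Z_{\mathbf 0}\big((0,\mathbf a),\mathbf p\big)\,v^{|\mathbf p|-|\mathbf g|}q^{e(\mathbf p,\mathbf g)} .$$

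*Proof.* We use the matching of rises with falls from [14]. For $s\ge1$, the factors $NN$ and $EE$ with midpoint at height $s$ alternate. Match each $NN$ with the next such $EE$. For each decorated rise, mark the first $E$ of its partner.

A decorated row starting at height $s$ gives a marked step ending at height $s$, and no return to height $0$ lies between them. So the area is the sum of the heights at which the unmarked east steps end. The composition counts the unmarked east steps between returns.

Break the path after each unmarked $E$. A marked step is always followed by an east step, so we obtain exactly the factorizations (5.1). Now apply Lemma 5.2. ∎

## 6. Proof of Theorem 2.3: one trace in two bases

Put
$$\mathbf E=\prod_{i=2}^m(1+x_0z_i)\;\prod_{r=1}^L\prod_{i=1}^m(1+x_rz_i).$$
For a power series $\phi$ in $z_1^{-1},\dots,z_m^{-1}$, define an operator on polynomials in $m-1$ variables by
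$$\mathcal M_\phi f=\Pr\big(\phi\,\mathbf E\,f(tz_2,\dots,tz_m)\big)\Big|_{z_m=0}.$$
In this section $\phi=\prod_i(z_i-v)^{-1}$, and we write $\mathcal M=\mathcal M_\phi$.

A particle at site $0$ affects no event of nonzero weight. So Lemma 3.2(1) and Proposition 4.1, applied in $m-1$ variables for round $0$, give
$$\mathbf E\,\Psi^{\mathbf c}_{\mathbf a}(z_2,\dots,z_m)=\sum_{\mathbf p}Z_{\mathbf c}\big((0,\mathbf a),\mathbf p\big)\,\Psi^{\mathbf c}_{\mathbf p}. \tag{6.1}$$
The same holds with $\mathbf 0$ in place of $\mathbf c$.

**Proposition 6.1.** $\displaystyle\sum_k v^k\operatorname{Rise}_{\alpha,k}=\sum_{\mathbf a\in\mathcal A_\alpha}[F_{\mathbf a}]\,\mathcal MF_{\mathbf a}$.

*Proof.* Rescaling the variables multiplies $F_{\mathbf a}$ by $t^{|\mathbf a|}$. Apply (6.1) with rates $\mathbf 0$. By (4.3),
$$\phi F_{\mathbf p}=\sum_{\mathbf g\le\mathbf p}v^{|\mathbf p|-|\mathbf g|}q^{e(\mathbf p,\mathbf g)}F_{\mathbf g-\mathbf 1}.$$
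By Lemmas 3.3 and 3.2(2), only $\mathbf g-\mathbf 1=(\mathbf a,0)$ contributes to the coefficient of $F_{\mathbf a}$. This gives the sum in Proposition 5.3. ∎

The geometric progression enters in the next lemma: deleting the entry $v$ from $\mathbf c$ leaves $t\mathbf c=(0,vt,vt^2,\dots)$.

**Lemma 6.2.** *If all $p_i\ge1$, then $\Pr(\phi\,\Psi^{\mathbf c}_{\mathbf p})=\Psi^{t\mathbf c}_{\mathbf p-\mathbf 1}$. Otherwise $\Pr(\phi\,\Psi^{\mathbf c}_{\mathbf p})=0$.*

*Proof.* Both $\Pr$ and multiplication by $\phi$ commute with the $T_i$, so we may assume that $\mathbf p$ is weakly increasing. Then $\phi\Psi^{\mathbf c}_{\mathbf p}$ is a product of one-variable factors
$$\frac{\pi^{\mathbf c}_p(z)}{z-v}=\begin{cases}O(z^{-1}),&p=0,\\ 1+O(z^{-1}),&p=1,\\ \pi^{t\mathbf c}_{p-1}(z),&p\ge2.\end{cases}$$
If $p_1=0$, Lemma 3.3(2) gives zero. Otherwise the same lemma replaces the initial factors with $p_i=1$ by $1$, one at a time. What remains is the polynomial $\Psi^{t\mathbf c}_{\mathbf p-\mathbf 1}$, which $\Pr$ fixes. ∎

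**Proposition 6.3.** $\displaystyle\sum_k v^k\operatorname{Val}_{\alpha,k}=\sum_{\mathbf a\in\mathcal A_\alpha}[\Psi^{t\mathbf c}_{\mathbf a}]\,\mathcal M\Psi^{t\mathbf c}_{\mathbf a}$.

*Proof.* By homogeneity, $\Psi^{t\mathbf c}_{\mathbf a}(tz)=t^{|\mathbf a|}\Psi^{\mathbf c}_{\mathbf a}(z)$. Then (6.1), Lemma 6.2 and Lemma 3.2(2) give
$$\mathcal M\Psi^{t\mathbf c}_{\mathbf a}=t^{|\mathbf a|}\sum_{\mathbf b\in\mathbb N^{m-1}}Z_{\mathbf c}\big((0,\mathbf a),(\mathbf b,0)+\mathbf 1\big)\,\Psi^{t\mathbf c}_{\mathbf b}.$$
Compare the diagonal entries with Proposition 5.1. ∎

The space has infinite rank, so the invariance of the trace needs an argument.

**Lemma 6.4.** *The right sides of Propositions 6.1 and 6.3 are equal.*

*Proof.* Write $\Psi^{t\mathbf c}_{\mathbf a}=\sum_{\mathbf b}U_{\mathbf b\mathbf a}F_{\mathbf b}$. By Lemma 3.2(3), the matrices $U$ and $U^{-1}$ only connect indices with the same zero set. The polynomial $\Psi^{t\mathbf c}_{\mathbf a}$ is homogeneous in $v$ and the $z_i$ jointly. So the $(\mathbf b,\mathbf a)$ entry of either matrix vanishes unless $|\mathbf b|\le|\mathbf a|$, and it is divisible by $v^{|\mathbf a|-|\mathbf b|}$.

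Let $\mathcal M_{\mathbf b'\mathbf b}=[F_{\mathbf b'}]\mathcal MF_{\mathbf b}$, which is divisible by $t^{|\mathbf b|}$. The sum in Proposition 6.3 is
$$\sum_{\mathbf a,\mathbf b,\mathbf b'\in\mathcal A_\alpha}(U^{-1})_{\mathbf a\mathbf b'}\,\mathcal M_{\mathbf b'\mathbf b}\,U_{\mathbf b\mathbf a}.$$
A nonzero term has $|\mathbf b|\le|\mathbf a|\le|\mathbf b'|$ and is divisible by $t^{|\mathbf b|}v^{|\mathbf b'|-|\mathbf b|}$. So only finitely many terms contribute to each monomial in $t$ and $v$. We may therefore sum over $\mathbf a$ first, which leaves $\sum_{\mathbf b\in\mathcal A_\alpha}\mathcal M_{\mathbf b\mathbf b}$. ∎

## 7. Proof of Theorem 2.6: two Theta operators

In this section $x_0=0$, so that $\mathbf E=\prod_i\sum_re_rz_i^r$.

### 7.1. Neguț operators

We recall the operators of [20], in the normalization of [3, 4]. For $\mathbf b\in\mathbb N^m$ and a symmetric function $f$, put
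$$D_{\mathbf b}f=\operatorname{CT}\Big(z^{-\mathbf b}\,\Omega\,K_{m-1}(z;tz_2,\dots,tz_m)\,\mathbf E\,f^\sharp\Big). \tag{7.1}$$
Here $f^\sharp$ is obtained from $f$ by replacing each power sum $p_r$ with $p_r+(1-q^r)(1-t^r)\sum_i(-z_i)^{-r}$.

For $\phi=\sum\phi_{\mathbf b}z^{-\mathbf b}$, write $D[\phi]=\sum\phi_{\mathbf b}D_{\mathbf b}$. By (3.2), the diagonal entries of $\mathcal M_\phi$ in the monomial basis sum to $D[\phi]\,1$. The monomials and the $F_{\mathbf a}$ are both homogeneous bases, so we can change basis one degree at a time. This gives
$$D[\phi]\,1=\sum_{\mathbf a\in\mathbb N^{m-1}}[F_{\mathbf a}]\,\mathcal M_\phi F_{\mathbf a}. \tag{7.2}$$

Let $\mathsf A,\mathsf B$ be noncommuting letters. On words that begin with $\mathsf A$ and end with $\mathsf B$, define $D(\mathsf A^{b_1}\mathsf B\cdots\mathsf A^{b_m}\mathsf B)=D_{\mathbf b}$, and extend linearly. We quote one fact:
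$$\Gamma_\gamma\,D(W)\,\Gamma_\gamma^{-1}=D(\eta W),\qquad \eta:\ \mathsf A\mapsto\mathsf A(1-\gamma\mathsf B),\quad \mathsf B\mapsto\mathsf B. \tag{7.3}$$
This is the symmetry $D_{\mathbf b}=E_{\mathbf a}$ of [4, §4.3], together with the adjoint action of the Delta operators on the transposed elements $E_{\mathbf a}$ [4, §§3–4]. The element $E_{\mathbf a}$ is indexed by the numbers of letters $\mathsf B$ following each $\mathsf A$. Commuting it with $\Delta_{p_r}$ gives the sum of the elements in which one index is raised by $r$.

We have $e_n=D(\mathsf A^n\mathsf B)1$. Taking the coefficient of $(-\gamma)^n$ in (7.3) gives $\nabla e_n=D((\mathsf{AB})^n\mathsf B)1$. A final entry $b_m=0$ can be dropped from (7.1) when $f=1$, since $z_m$ then occurs only with nonnegative powers. Hence
$$\nabla e_n=D\big((\mathsf{AB})^n\big)1. \tag{7.4}$$

**Proposition 7.1.** *We have*
$$\sum_{n\ge1}\sum_{k,l\ge0}u^kv^l\,\Theta_{e_k}\Theta_{e_l}\nabla e_n=\sum_{m\ge1}D[\phi_m]\,1,\qquad
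\phi_m=\frac{\prod_{i<m}(1+uv/z_i)}{\prod_{i\le m}z_i(1-u/z_i)(1-v/z_i)} .$$

*Proof.* We work with formal series in $u,v,\gamma$. Let $\mathcal P$ be multiplication by $\sum_{k,l}u^kv^le_k[X/M]e_l[X/M]$, and put $G(y)=(1-uy)^{-1}(1-vy)^{-1}$. The substitution $\sharp$ multiplies $\sum_k u^ke_k[X/M]$ by $\prod_i(1-u/z_i)$. So (7.1) gives
$$\mathcal P\,D(W)\,\mathcal P^{-1}=D(\rho W),\qquad \rho:\ \mathsf A\mapsto\mathsf A,\quad \mathsf B\mapsto G(\mathsf A)\mathsf B .$$

Let $\mathcal T_\gamma=\Gamma_\gamma\mathcal P\Gamma_\gamma^{-1}$ and $\theta=\eta\rho\eta^{-1}$. Then
$$\mathcal T_\gamma D(W)1=D(\theta W)\,\mathcal T_\gamma1. \tag{7.5}$$
On functions of positive degree, the factors $1-\gamma$ from the corner cell cancel in $\mathcal T_\gamma$. There it is regular at $\gamma=1$, with value $\sum u^kv^l\Theta_{e_k}\Theta_{e_l}$. Also $\mathcal T_\gamma1=\Gamma_\gamma\mathcal P1$ has coefficients polynomial in $\gamma$, and it equals $1$ at $\gamma=1$.

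Put $\mathsf Y=\mathsf A(1-\gamma\mathsf B)$. Applying $\eta^{-1}$, $\rho$ and $\eta$ in turn gives
$$\theta(\mathsf{AB})=\mathsf Y\big(G(\mathsf Y)^{-1}-\gamma\mathsf B\big)^{-1}\mathsf B .$$
Direct multiplication shows that
$$G(\mathsf Y)^{-1}-\gamma\mathsf B=\big(G(\mathsf A)^{-1}-\gamma uv\,\mathsf{ABA}\big)(1-\gamma\mathsf B).$$
With $\mathsf C=\mathsf A\,G(\mathsf A)\,\mathsf B$, it follows that
$$\theta(\mathsf{AB})=\mathsf A\big(G(\mathsf A)^{-1}-\gamma uv\,\mathsf{ABA}\big)^{-1}\mathsf B=\sum_{j\ge0}(\gamma uv\,\mathsf{AC})^j\,\mathsf C .$$

Each coefficient of $u^kv^l$ here is polynomial in $\gamma$. So we may take $W=(\mathsf{AB})^n$ in (7.5) and set $\gamma=1$. At that value,
$$\sum_{n\ge1}\theta(\mathsf{AB})^n=\sum_{m\ge1}\big((1+uv\mathsf A)\mathsf C\big)^{m-1}\mathsf C .$$
The image of the $m$th term under $D$ is $D[\phi_m]$. Now use (7.4). ∎

### 7.2. Coloured paths

**Proposition 7.2.** *The function $D[\phi_m]\,1$ is the sum of*
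$$u^{\#\mathrm{red}}\,v^{\#\mathrm{blue}}\,q^{\operatorname{dinv}-\operatorname{einv}}\,t^{\operatorname{area}}\,x^P$$
*over coloured paths with $m$ cuts. Moreover $\operatorname{dinv}\ge\operatorname{einv}$ for every coloured path.*

*Proof.* Expand (7.2). First use (6.1) with rates $\mathbf 0$, then (4.3) with parameter $u$, and then (4.3) with parameter $v$. Divide by $z_1\cdots z_m$, project, and set $z_m=0$. By (3.3), the numerator of $\phi_m$ can then be applied using (4.2) in $m-1$ variables.

A term of the result consists of the following data:

- a history without stalls from $(0,\mathbf a)$ to some $\mathbf p$;
- vectors $\mathbf p\ge\mathbf p'\ge\mathbf p''$;
- a set $J\subseteq\{1,\dots,m-1\}$ such that $\mathbf g:=\mathbf p''-\mathbf 1_J$ equals $(\mathbf a,0)+\mathbf 1$.

Its exponent of $q$ is the nonnegative integer
$$\sum_\beta d(\beta)+e(\mathbf p,\mathbf p')+e(\mathbf p',\mathbf p'')+\#\{i<j<m: i\in J,\ j\notin J,\ g_i=g_j\}. \tag{7.6}$$

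Form the path (5.1). In block $j$, colour the descent from $p_j$ to $p_j'$ red and the descent from $p_j'$ to $p_j''$ blue. If $j\notin J$, one step remains, and we make it plain. If $j\in J$, two steps remain. We colour them blue and then red, and call this blue step *special*.

The cuts are exactly the last steps of the blocks, and every coloured path with $m$ cuts arises once. The powers of $u,v,t$ and the monomial $x^P$ are as claimed. It remains to compare (7.6) with $\operatorname{dinv}$.

By Lemma 5.2, $\operatorname{dinv}=\sum d(\beta)+e(\mathbf p,\mathbf g)$. Here $e(\mathbf p,\mathbf g)$ counts the pairs $(\sigma,\tau)$ of east steps in which $\sigma$ is not a cut, $\tau$ lies in a later block $j$, and $\tau$ starts at the height where $\sigma$ ends. The last three terms of (7.6) count some of these pairs. We list the pairs that they miss.

*Case 1: $\sigma$ is red.* The pair is missed when the level of $\tau$ lies in $[g_j,p'_j-1]$, that is, when $\tau$ immediately follows a blue step. Replace $\tau$ by that blue step. We obtain the pairs of type (1) in Definition 2.5 whose red step is not a cut. Such a red step has level at least $2$, so it is never paired with the last step of the path.

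*Case 2: $\sigma$ is blue and not special.* The pair is missed when the level of $\tau$ lies outside $[p_j'',p_j']$, that is, when $\tau$ is red. These are the pairs of type (2) whose blue step is not special.

*Case 3: $\sigma$ is special.* The pair is missed when $\tau$ is red, is blue, or is the last step. If $\tau$ is red, we obtain the remaining pairs of type (2). Otherwise replace $\sigma$ by the red cut that follows it. This gives the remaining pairs of type (1).

So (7.6) equals $\operatorname{dinv}-\operatorname{einv}$. ∎

## 8. Conclusion and further questions

*Proof of Theorem 2.3.* Combine Propositions 6.1 and 6.3 with Lemma 6.4, and take the coefficient of $v^k$. The bound $L$ on the labels was arbitrary. ∎

*Proof of Corollary 2.4 and the Main Result.* Substitute Theorem 2.3 into Theorem 3.1. ∎

*Proof of Theorem 2.6.* In Propositions 7.1 and 7.2, take the coefficient of $u^kv^l$ in degree $n$. This gives the formula and the nonnegativity of the exponents.

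The statistics area and einv do not depend on the labels. For a fixed Dyck path, the sum of $q^{\operatorname{dinv}}x^P$ over positive labellings is an LLT polynomial [21] with Schur coefficients in $\mathbb N[q]$ [12]. Since $\operatorname{dinv}\geq\operatorname{einv}$, dividing it by $q^{\operatorname{einv}}$ keeps these coefficients in $\mathbb N[q]$. ∎

**Question 8.1.** Is there a weight-preserving bijection between rise-decorated and valley-decorated paths? By Theorem 2.3, one may require it to preserve the composition.

**Question 8.2.** Theorem 2.6 uses two colours of east steps, while the model proposed at $q=1$ in [9] decorates rises and valleys on the same path. Is there an explicit $q$-statistic on those objects?

**Question 8.3.** With three or more Theta operators, the computation in Proposition 7.1 no longer produces factors covered by Lemma 4.2. Is there a positive path formula for $\Theta_{e_{k_1}}\cdots\Theta_{e_{k_r}}\nabla e_n$ for all $r$?
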